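\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amssymb}

\newenvironment{proof}{\noindent{\sc Proof}.\enspace}{\rule{2mm}{2mm}\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Rn}{\mathbf{R}^n}
\newcommand{\capa}{\mathcal{C}}
\newcommand{\Bb}{\overline{B}}
\newcommand{\mean}[1]{\frac{1}{|#1|}\int_{#1}}
\newcommand{\step}[1]{\smallskip{\bf #1.}}

\title{Thinness and the Wiener Test for Polyharmonic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\noindent
{\sc abstract}.
We study boundary continuity of solutions to the Dirichlet problem for
$(-\Delta)^m$, $m\geq 2$, in arbitrary domains of $\Rn$, $n>2m$.
Maz'ya proved that the regular points are described by a Wiener test when
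$n\leq 2m+2$, and when $m=2$, $n=7$. We settle the remaining dimensions.
The test is always necessary, and this holds for every elliptic operator
with real constant coefficients. It is sufficient for $(-\Delta)^m$ only in
the cases found by Maz'ya. In particular it fails for the biharmonic
equation in every dimension $n\geq 8$. For $n\geq 9$ a solution with
smooth data can be unbounded at a point which has an exterior cone.

\bigskip
\centerline{\bf AMS subject classification: 35J40, 31B30, 31B15}

\section{Introduction}

\subsection{Regular points for higher order equations}

Wiener \cite{W} proved that a boundary point is regular for the Laplace
equation precisely when the complement of the domain is not thin there.
The corresponding problem for equations of higher order was taken up by
Maz'ya in the 1970s. We recall its formulation from \cite{M02}.

Let $m\geq2$, $n>2m$, and let
\begin{equation}\label{L}
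L=(-1)^m\sum_{|\alpha|=|\beta|=m}a_{\alpha\beta}\,\partial^{\alpha+\beta},
\qquad
\sum a_{\alpha\beta}\,\xi^{\alpha+\beta}>0\quad\mbox{for }\xi\neq0,
\end{equation}
with real constants $a_{\alpha\beta}=a_{\beta\alpha}$. The main example is
$(-\Delta)^m$. Let $\Omega\subset\Rn$ be a bounded open set,
$0\in\partial\Omega$, and $K=\Rn\setminus\Omega$. For
$f\in C_0^\infty(\Omega)$ denote by $u_f$ the solution of
\begin{equation}\label{dirichlet}
Lu=f\quad\mbox{in }\Omega,\qquad u\in W^{m,2}_0(\Omega),
\end{equation}
extended by zero to $K$. The point $0$ is {\it regular} if $u_f(x)\to0$ as
$\Omega\ni x\to0$ for every such $f$. The capacity of a compact set $E$ is
\[
\capa(E)=\inf\Big\{\int_{\Rn}|\nabla^m\eta|^2\colon\
\eta\in C_0^\infty(\Rn),\ \eta=1\mbox{ near }E\Big\}.
\]
Write $B_r$ for the open ball of radius $r$ centred at $0$. The set $K$ is
{\it not thin} at $0$ if
\begin{equation}\label{wiener}
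\int_0^1\kappa(r)\,\frac{dr}{r}=+\infty,
\qquad\mbox{where}\quad
\kappa(r)=\frac{\capa(K\cap\Bb_r)}{r^{n-2m}}.
\end{equation}
The problem is whether regularity is equivalent to (\ref{wiener}).

Maz'ya \cite{M79} showed that (\ref{wiener}) implies regularity for
$\Delta^2$ when $n=5,6,7$. Maz'ya and Donchev \cite{MD} did the same for
$(-\Delta)^m$ when $n=2m+1$, $2m+2$. In \cite{M02} Maz'ya proved that
{\it for $L=(-\Delta)^m$ and any $\Omega$, the point $0$ is regular if and
only if (\ref{wiener}) holds, provided}
\begin{equation}\label{range}
n\leq 2m+2\qquad\mbox{or}\qquad (m,n)=(2,7).
\end{equation}
Both implications are derived there from a positivity property of the form
$\int Lu\cdot uF$, where $F$ is the fundamental solution. The polyharmonic
operator has this property only in the range (\ref{range}). The same paper
treats $n=2m$ for all $L$. For $n\leq2m+1$, Mayboroda and Maz'ya
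\cite{MM14}, \cite{MM18} later obtained sharp bounds for the derivatives of
polyharmonic functions, and a Wiener test for their continuity.

In higher dimensions Maz'ya and Nazarov \cite{MN} found fourth order
operators, for $n\geq8$, for which the vertex of a cone is irregular.
These operators are different from $\Delta^2$. For the polyharmonic
operator itself the question was whether the restriction (\ref{range})
comes from the equation or from the method, see \cite{M02}, \cite{M18} and
the survey \cite{BM}. To our knowledge, outside (\ref{range}) neither
implication had been decided, and it was not known whether $u_f$ must be
bounded.

\subsection{Main theorem}

The restriction comes from the equation.

\begin{theorem}\label{main}
Let $L=(-\Delta)^m$, $m\geq2$, $n>2m$. The two statements below are
equivalent.

\noindent
(i) For every bounded domain $\Omega\subset\Rn$ with $0\in\partial\Omega$,
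the point $0$ is regular if and only if (\ref{wiener}) holds.

\noindent
(ii) The pair $(m,n)$ satisfies (\ref{range}).
\end{theorem}

The implication (ii)$\Rightarrow$(i) is the theorem of Maz'ya quoted above.
The next two theorems say what happens to each half of the test outside
(\ref{range}). Necessity survives. In fact thinness has an exact meaning
for every operator and in every dimension $n>2m$.

\begin{theorem}\label{necessity}
Let $L$ be any operator (\ref{L}). The set $K$ is thin at $0$ if and only
if there is $f\in C_0^\infty(\Omega)$ such that
\begin{equation}\label{variation}
\int_\Omega|\nabla u_f|\,\frac{dx}{|x|^{n-1}}<+\infty
\end{equation}
and $u_f$ has a nonzero limit at $0$ along almost every ray. In this case
almost every ray from $0$ has an initial open segment in $\Omega$.
In particular, (\ref{wiener}) is necessary for regularity.
\end{theorem}

Sufficiency fails in all the remaining cases.

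\begin{theorem}\label{failure}
Let $L=(-\Delta)^m$.

\noindent
(a) Suppose that $m=2$, $n\geq9$, or that $m\geq3$, $n\geq2m+3$. There are
a bounded domain $\Omega$ with $0\in\partial\Omega$, a function
$f\in C_0^\infty(\Omega)$, and $c,\gamma>0$, such that $K$ contains a solid
circular cone with vertex $0$, and
\[
\sup_{\Omega\cap B_r}u_f\geq c\,r^{-\gamma},\qquad
\inf_{\Omega\cap B_r}u_f\leq-c\,r^{-\gamma}
\qquad\mbox{for all small }r>0.
\]

\noindent
(b) Suppose that $m=2$, $n=8$. There are a bounded domain $\Omega$ with
$0\in\partial\Omega$ satisfying (\ref{wiener}), and
$f\in C_0^\infty(\Omega)$, such that
\[
\liminf_{x\to0}u_f(x)<0<\limsup_{x\to0}u_f(x).
\]
\end{theorem}

The method comes from Labutin's Wiener test for complete conformal metrics
of negative scalar curvature \cite{Lab}, see also \cite{Lab03}, \cite{MV}.
There a capacitary cut-off function shows that the part of $K$ in one shell
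influences the solution by an amount linear in its capacity. The shells are
summed into an integral with the weight $|x|^{1-n}$, and radial projection
then yields a ray of finite length. We apply this scheme to $|\nabla u|$ in
place of the length element. The comparison principle used in \cite{Lab} is
not available. Instead we use the cut-off function twice, and sum the
shells by an iteration of Campanato's type.

The same estimates carry a solution across the gaps between widely spaced
shells of large capacity. Such a shell $S$ multiplies the mean value of the
solution by approximately $1-U_S(0)$, where $U_S$ is its capacitary
potential. The weighted positivity of \cite{M02} gives $0<U_S<2$, so that
the factor has modulus less than one. We show that outside (\ref{range})
it can be less than $-1$, or arbitrarily close to $-1$ if $(m,n)=(2,8)$.
This step combines two classical ideas. Riesz potentials of order greater
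than two violate the maximum principle \cite{Land}, and a set of many small
holes can impose a boundary condition different from the one on each hole
\cite{MK}, \cite{CM}.

\begin{remark}
For $(m,n)=(2,8)$ we do not know whether $u_f$ can be unbounded. Our
domains have infinitely many holes, and we make no claim about Lipschitz
domains.
\end{remark}

\subsection{Examples}

\begin{example}
The number $8$ can be read off from an explicit function. Put
\[
V(x)=\frac n4-\frac{n-4}{4}|x|^2\quad(|x|\leq1),\qquad
V(x)=\frac n4|x|^{4-n}-\frac{n-4}{4}|x|^{2-n}\quad(|x|\geq1).
\]
It is of class $C^2$, biharmonic off the unit sphere, and equal to $1$ on
the sphere. By the proof of Lemma~\ref{sieve}, it is the limit of the
capacitary potentials of suitable unions of small balls placed on the
sphere. The corresponding factor is $1-V(0)=1-n/4$. Its modulus is less
than $1$ exactly for $n=5,6,7$.
\end{example}

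\begin{example}
In the domain of Theorem~\ref{failure}(a), the Green function of
$(-\Delta)^m$ satisfies no bound $|G(x,y)|\leq C|x-y|^{2m-n}$, even with
$C$ depending on the domain. Such a bound would make every $u_f$ bounded.
\end{example}

\begin{example}
Write $x=(x',x_n)$. Suppose that near $0$ the set $K$ is the cusp
$\{x_n\geq0,\ |x'|\leq h(x_n)\}$, where $h$ is continuous and
nondecreasing, and $0<h(t)\leq t$ for $t>0$. By (\ref{cylinder}) below and
Theorem~\ref{necessity}, its vertex is irregular for every operator
(\ref{L}) as soon as
\[
\int_0^1\Big(\frac{h(r)}{r}\Big)^{n-2m-1}\frac{dr}{r}<+\infty.
\]
\end{example}

\subsection{Organisation of the paper}

Section 2 introduces local solutions and capacitary potentials. Section 3
contains the estimates for a shell of small capacity, for a sequence of
such shells, and for a shell of arbitrary capacity. In section 4 we deduce
Theorems~\ref{necessity} and~\ref{failure}, and with them
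Theorem~\ref{main}.

The letter $C$ stands for positive constants which depend only on $m$, $n$
and $L$. The relation $A\lesssim B$ means $A\leq CB$, and $A\asymp B$ means
that both $A\lesssim B$ and $B\lesssim A$. Until section~\ref{secsieve}
the operator $L$ is an arbitrary operator (\ref{L}).

\section{Preliminaries on the equation and capacity}

\subsection{Local solutions}

Put
\[
[u,v]=\int\sum a_{\alpha\beta}\,\partial^\alpha u\,\partial^\beta v,
\qquad \|v\|=[v,v]^{1/2}.
\]
The Fourier transform gives $\|v\|\asymp\|\nabla^mv\|_{L^2}$ on
$C_0^\infty(\Rn)$. Let $H$ be the completion of $C_0^\infty(\Rn)$ in this
norm. Since $n>2m$, the Sobolev inequality gives
\begin{equation}\label{embed}
\sum_{k=0}^m r^k\Big(\mean{B_r}|\nabla^kv|^2\Big)^{1/2}
\lesssim r^{m-n/2}\|v\|,\qquad v\in H.
\end{equation}
In particular, multiplication by a test function is bounded on $H$.

The fundamental solution $F$ of $L$ is even, smooth off the origin, and
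homogeneous of degree $2m-n$. If $\mu\in W^{-m,2}(\Rn)$ has compact support,
then $F*\mu\in H$ and $[F*\mu,v]=\langle\mu,v\rangle$ for $v\in H$.
If $Lh=0$ in $B_r$, then for $0\leq k\leq m$
\begin{equation}\label{interior}
r^k\sup_{B_{r/2}}|\nabla^kh|\lesssim\mean{B_r}|h|.
\end{equation}

For a closed set $K$ let $H(K)$ be the closure of
$C_0^\infty(\Rn\setminus K)$ in $H$. Its elements vanish almost everywhere
on $K$. If $K$ is compact, $H(K)$ contains every element of $H$ vanishing
near $K$. If $\Omega=\Rn\setminus K$ is bounded, then
$H(K)=W^{m,2}_0(\Omega)$.

We call $u\in W^{m,2}_{loc}(B_r)\cap W^{1,1}(B_r)$ a {\it $K$-solution in
$B_r$} if $Lu=0$ in $B_r\setminus K$ and $\zeta u\in H(K)$ for all
$\zeta\in C_0^\infty(B_r)$. By approximation,
\begin{equation}\label{weak}
[u,v]=0\qquad\mbox{for all $v\in H(K)$ with compact support in }B_r.
\end{equation}
The function $u_f$ is a $K$-solution in any ball $B_r$ on which $f$
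vanishes. With $u$ we associate
\[
M(r)=\mean{B_r}u,\qquad D(r)=\frac{r}{|B_r|}\int_{B_r}|\nabla u|,\qquad
N(r)=|M(r)|+D(r).
\]
These quantities, like $\kappa(r)$, are unchanged when $u$, $K$ and $r$ are
dilated together. By the Poincar\'e inequality,
\begin{equation}\label{poincare}
\mean{B_r}|u-M(r)|\lesssim D(r),\qquad \mean{B_r}|u|\lesssim N(r).
\end{equation}

\subsection{Capacity}

Let $E$ be compact. Denote by $P_E$ the orthogonal projection of $H$ onto
$H(E)^\perp$. The {\it capacitary potential} of $E$ is $U_E=P_E\chi$, where
$\chi$ is any test function equal to $1$ near $E$. It is the element of
least norm in $\chi+H(E)$. Hence
\[
\|U_E\|^2\asymp\capa(E),\qquad LU_E=0\ \mbox{ off }E,\qquad
U_E=1\ \mbox{ a.e. on }E.
\]

The capacity is monotone, and $\capa(tE)=t^{n-2m}\capa(E)$. Thus
$\kappa(r)\lesssim1$, and $\kappa(r)\lesssim\kappa(t)$ for $r\leq t\leq2r$.
A product of standard cut-off functions shows that
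\begin{equation}\label{cylinder}
\capa\big(\{|x'|\leq t,\ |x_n|\leq r\}\big)\lesssim r\,t^{n-2m-1},
\qquad 0<t\leq r.
\end{equation}
If $\eta$ is admissible for $E$ and $\chi$ is a standard cut-off function
for $\Bb_t$, then $\eta+\chi-\eta\chi$ is admissible for the union. By
(\ref{embed}), $\|\eta\chi\|\lesssim\|\eta\|$. Therefore
\begin{equation}\label{union}
\capa(E\cup\Bb_t)\lesssim\capa(E)+t^{n-2m}.
\end{equation}

\subsection{Two lemmas}

The first lemma is a form of the Caccioppoli inequality.

\begin{lemma}\label{cacc}
Let $z\in W^{m,2}_{loc}(B_1)\cap L^1(B_1)$ and $A\geq0$. Suppose that
\[
[z,\zeta^2z]\leq A\|\zeta^2z\|+A^2\|\zeta^2\|_{C^{2m}}
\qquad\mbox{for all }\zeta\in C_0^\infty(B_1).
\]
Then for $1/2\leq t_0<1$
\[
\|z\|_{W^{m,2}(B_{t_0})}\leq C(t_0)\big(A+\|z\|_{L^1(B_1)}\big).
\]
In particular this holds with $A=0$ for every $K$-solution in $B_1$.
\end{lemma}

\begin{proof}
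Put $Y(t)=\|z\|_{W^{m,2}(B_t)}$, and let $t_0\leq s<t\leq(1+t_0)/2$. Take
$\zeta\in C_0^\infty(B_t)$ with $\zeta=1$ on $B_s$ and
$|\nabla^k\zeta|\lesssim(t-s)^{-k}$ for $k\leq2m$. In the difference
$[\zeta z,\zeta z]-[z,\zeta^2z]$ the products of two derivatives of $z$ of
order $m$ cancel. Hence
\[
Y(s)^2\lesssim\|\zeta z\|^2\lesssim
(t-s)^{-2m}\big(AY(t)+A^2+Y(t)\|z\|_{W^{m-1,2}(B_t)}\big).
\]
By the Gagliardo--Nirenberg inequality,
$\|z\|_{W^{m-1,2}(B_t)}\lesssim Y(t)^{b}\|z\|_{L^1(B_1)}^{1-b}$ with
$b=b(m,n)<1$. Young's inequality now gives
\[
Y(s)\leq\tfrac12Y(t)+C(t-s)^{-C}\big(A+\|z\|_{L^1(B_1)}\big).
\]
The standard iteration lemma \cite[Ch.~V, Lemma 3.1]{G} removes the first
term on the right. The last assertion follows from (\ref{weak}).
\end{proof}

The second lemma supplies solutions of (\ref{dirichlet}) which are close to
$1$ on a ball where $K$ has small capacity.

\begin{lemma}\label{start}
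Let $\Omega=\Rn\setminus K$ be bounded, $r>0$, and $k>\kappa(3r)$. There is
$f\in C_0^\infty(\Omega\setminus\Bb_r)$ such that $u=u_f$ satisfies
\[
|M(r)-1|+D(r)\lesssim k^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $E=K\cap\Bb_{3r}$, and take $\chi\in C_0^\infty(B_{3r})$ equal to $1$
on $B_{2r}$. The function $u_0=\chi(1-U_E)$ belongs to $H(K)$ and is a
$K$-solution in $B_{2r}$. By (\ref{embed}) it satisfies
$|M(r)-1|+D(r)\lesssim\kappa(3r)^{1/2}$. So it is enough to show that $u_0$
lies in the closure of
$Z=\{u_f\colon f\in C_0^\infty(\Omega\setminus\Bb_r)\}$ in $H(K)$.

Let $v\in H(K)$ be orthogonal to $Z$. Since $[u_f,v]=\int fv$, the function
$v$ vanishes almost everywhere in $\Omega\setminus\Bb_r$. It also vanishes
almost everywhere on $K$, so its support is contained in $\Bb_r$.
By (\ref{weak}), $[u_0,v]=0$. Thus $u_0\in Z^{\perp\perp}=\overline Z$.
\end{proof}

\section{Capacitary estimates}

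An energy argument shows that removing $K$ perturbs a solution by
$O(\kappa^{1/2})$. This is too large to be summed under the assumption of
thinness. The first theorem gives an error linear in $\kappa$, at the price
of a weaker norm. It plays the part of Lemma~2.1 and Theorem~3.1
of~\cite{Lab}.

\begin{theorem}\label{oneshell}
Let $u$ be a $K$-solution in $B_1$. Then $u=h+w$ in $B_1$, where $Lh=0$ in
$B_{1/32}$ and
\[
\|w\|_{W^{1,1}(B_1)}\lesssim\kappa(1)\,N(1).
\]
\end{theorem}

\begin{proof}
{\bf 1.}
Fix $k$ with $\kappa(1)<k\leq\kappa(1)+1$, and a test function $\eta$ equal
to $1$ near $K\cap\Bb_1$ with $\|\eta\|^2\lesssim k$. The distribution
$\mu=Lu$ in $B_1$ is supported in $K$. For a fixed cut-off function
$\chi\in C_0^\infty(B_t)$, $t<1$, put $w_\chi=F*(\chi\mu)$. We claim that
\begin{equation}\label{dual}
\|w_\chi\|_{W^{1,1}(B_1)}\leq C(\chi)\,k^{1/2}\,\|\mu\|_{W^{-m,2}(B_t)}.
\end{equation}
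Indeed, let $\psi\in C_0^\infty(B_1)$, $|\psi|\leq1$, and $|\alpha|\leq1$.
The derivatives of $F$ of order at most $m+1$ are locally integrable,
because $m+1\leq2m-1$. So $\varphi=\partial^\alpha F*\psi$ satisfies
$\|\varphi\|_{C^m(B_1)}\lesssim1$. Since $\eta=1$ near the support of
$\chi\mu$,
\[
\Big|\int\psi\,\partial^\alpha w_\chi\Big|
=|\langle\mu,\chi\varphi\rangle|
=|\langle\mu,\chi\varphi\eta\rangle|
\leq C(\chi)\|\mu\|_{W^{-m,2}(B_t)}\|\eta\|_{W^{m,2}(B_1)}.
\]
Together with (\ref{embed}) this proves (\ref{dual}).

\step{2}
Write $N=N(1)$. We claim that
\begin{equation}\label{musmall}
\|\mu\|_{W^{-m,2}(B_{1/16})}\lesssim k^{1/2}N.
\end{equation}
By Lemma~\ref{cacc} and (\ref{poincare}),
$\|\mu\|_{W^{-m,2}(B_{1/2})}\lesssim N$. Take
$\chi_1\in C_0^\infty(B_{1/2})$ equal to $1$ on $B_{1/3}$, and put
$w_1=w_{\chi_1}$, $h_1=u-w_1$. Then $Lh_1=0$ in $B_{1/3}$, and
(\ref{dual}), (\ref{interior}) give
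\[
\|w_1\|_{L^1(B_1)}\lesssim k^{1/2}N,\qquad
\|h_1\|_{C^m(B_{1/6})}\lesssim N.
\]
Take $\chi_2\in C_0^\infty(B_{1/6})$ equal to $1$ on $B_{1/8}$, and put
$v=\chi_2h_1\eta$. Then $\|v\|\lesssim k^{1/2}N$. In $B_{1/8}$ consider
\[
z=w_1+v=u-(1-\eta)h_1.
\]
For $\zeta\in C_0^\infty(B_{1/8})$ we have $\zeta^2z\in H(K)$. Since
$Lw_1=Lu$ in this ball, (\ref{weak}) gives $[w_1,\zeta^2z]=0$. Hence
$[z,\zeta^2z]=[v,\zeta^2z]\leq\|v\|\,\|\zeta^2z\|$. Lemma~\ref{cacc},
scaled to $B_{1/8}$, yields
\[
\|w_1\|_{W^{m,2}(B_{1/16})}\lesssim\|v\|+\|z\|_{L^1(B_{1/8})}
\lesssim k^{1/2}N.
\]
As $\mu=Lw_1$ in $B_{1/16}$, this proves (\ref{musmall}).

\step{3}
Take $\chi_3\in C_0^\infty(B_{1/16})$ equal to $1$ on $B_{1/32}$, and put
$w=w_{\chi_3}$, $h=u-w$. By (\ref{dual}) and (\ref{musmall}),
$\|w\|_{W^{1,1}(B_1)}\lesssim kN$. The function $w$ does not depend on $k$,
so we may let $k\to\kappa(1)$.
\end{proof}

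Now we sum the contributions of successive shells.

\begin{theorem}\label{sum}
There are $\theta\in(0,1/64]$ and $\varepsilon_0>0$, depending only on
$m,n,L$, with the following property. Let $u$ be a $K$-solution in $B_r$,
let $r_j=\theta^jr$ for $j\geq0$, and let $J\leq\infty$. If
\[
\varepsilon=\sum_{j<J}\kappa(r_j)\leq\varepsilon_0,
\]
then
\begin{equation}\label{sumest}
\sum_{j\leq J}D(r_j)+\sup_{j\leq J}|M(r_j)-M(r)|
\lesssim D(r)+\varepsilon|M(r)|.
\end{equation}
For $J=\infty$ the index runs over all nonnegative integers.
\end{theorem}

\begin{proof}
{\bf 1.}
Let first $r=1$, and write $u=h+w$ as in Theorem~\ref{oneshell}. Applying
(\ref{interior}) to $\nabla h$ in $B_{1/32}$ we get
\[
\sup_{B_{1/64}}|\nabla h|\lesssim D(1)+\kappa(1)N(1).
\]
Hence for $\theta\leq1/64$
\[
D(\theta)\leq C\theta D(1)+C\theta^{1-n}\kappa(1)N(1).
\]
Fix $\theta$ so that $C\theta\leq1/2$. After scaling, and using
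(\ref{poincare}), we obtain for any $r$
\begin{equation}\label{recursion}
D(r_{j+1})\leq\tfrac12D(r_j)+C\kappa(r_j)N(r_j),\qquad
|M(r_{j+1})-M(r_j)|\lesssim D(r_j).
\end{equation}

\step{2}
We may assume that $J$ is finite. Put $X=\sum_{j\leq J}D(r_j)$. The second
inequality in (\ref{recursion}) gives $|M(r_j)-M(r)|\lesssim X$, and so
$N(r_j)\lesssim|M(r)|+X$, for $j\leq J$. Summing the first inequality over
$j<J$ we find
\[
X\leq D(r)+\tfrac12X+C\varepsilon\big(|M(r)|+X\big).
\]
If $C\varepsilon_0\leq1/4$, then (\ref{sumest}) follows.
\end{proof}

It remains to describe the effect of a shell whose capacity is not small.
Call a compact subset $S$ of $\{1/2<|x|<2\}$ a {\it shell}, and define its
{\it factor} by
\[
T(S)=1-U_S(0).
\]
From (\ref{embed}) and (\ref{interior}) we have
\begin{equation}\label{Ubound}
\|U_S\|_{C^1(B_{1/4})}\lesssim\capa(S)^{1/2}\lesssim1.
\end{equation}

\begin{theorem}\label{thick}
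There is $R_0=R_0(m,n,L)\geq6$ such that for every shell $S$ and every
$R\geq R_0$ one can find $\delta=\delta(S,R)>0$ with the following
property. Suppose that $K\cap\Bb_R=S\cup K'$, where $K'$ is compact and
$\capa(K')\leq\delta$. Then every $K$-solution $u$ in $B_R$ satisfies
\begin{align}
D(1/R)&\lesssim R^{-1/2}N(R),\label{thick1}\\
|M(1/R)-T(S)M(R)|&\lesssim D(R)+R^{-1/2}N(R).\label{thick2}
\end{align}
The implied constants do not depend on $S$ or $R$.
\end{theorem}

\begin{proof}
{\bf 1.}
Let first $u$ be an $S$-solution in $B_R$. The distribution $Lu$ in $B_R$
is supported in $S$. Put $w=F*Lu$ and $h=u-w$. Then $Lh=0$ in $B_R$ and
$w\in H(S)^\perp$. Take $\chi\in C_0^\infty(B_3)$ equal to $1$ on $B_2$.
Since $w+\chi h=\chi u+(1-\chi)w\in H(S)$, we have $w=-P_S(\chi h)$.
Therefore
\begin{equation}\label{decomp}
u=h(0)(1-U_S)+e,\qquad e=\big(h-h(0)\big)-P_S\big(\chi(h-h(0))\big).
\end{equation}

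Let $Q$ be the mean value of $|h|$ over $B_R$. By (\ref{interior}),
\[
|h(0)|\lesssim Q,\qquad\|h-h(0)\|_{C^m(B_3)}\lesssim Q/R.
\]
Hence $\|w\|\lesssim Q$. Since $n/2-m\geq1/2$, estimate (\ref{embed}) shows
that the mean value of $|w|$ over $B_R$ is at most $CR^{-1/2}Q$. Thus
$Q\lesssim N(R)+R^{-1/2}Q$, and $Q\lesssim N(R)$ if $R_0$ is large. Applying
(\ref{interior}) to $h-M(R)$ we obtain
\begin{equation}\label{h0}
|h(0)-M(R)|\lesssim\mean{B_R}\big(|u-M(R)|+|w|\big)
\lesssim D(R)+R^{-1/2}N(R).
\end{equation}

The remainder $e$ satisfies $Le=0$ in $B_{1/2}$, and its norm in
$L^1(B_{1/2})$ is at most $CN(R)/R$. So
$\|e\|_{C^1(B_{1/4})}\lesssim N(R)/R$. From (\ref{decomp}) and
(\ref{Ubound}) we conclude that in $B_{1/R}$
\[
|\nabla u|\lesssim N(R),\qquad|u-T(S)h(0)|\lesssim N(R)/R.
\]
Together with (\ref{h0}) this proves (\ref{thick1}), (\ref{thick2}) for
$S$-solutions, with some constant $C_1$.

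\step{2}
Fix $S$ and $R$. We claim that both estimates hold with the constant $2C_1$
once $\capa(K')$ is small enough. Otherwise one of them fails for a
sequence of $K_i$-solutions $u_i$, where $K_i\cap\Bb_R=S\cup K_i'$ and
$\capa(K_i')\to0$. Denote the quantities associated with $u_i$ by $M_i$,
$D_i$, $N_i$, and normalise so that $N_i(R)=1$.

By Lemma~\ref{cacc} and Rellich's theorem, a subsequence converges to some
$u$ weakly in $W^{m,2}_{loc}(B_R)$, and strongly in $W^{1,1}_{loc}(B_R)$
and in $L^1(B_R)$. Consequently $M_i(R)$, $M_i(1/R)$ and $D_i(1/R)$
converge to the corresponding quantities for $u$, while
$D(R)\leq\liminf D_i(R)$ and $N(R)\leq1$.

For $\zeta\in C_0^\infty(B_R)$ we have $\zeta u_i\in H(K_i)\subset H(S)$,
so $\zeta u\in H(S)$. Choose test functions $\eta_i$ equal to $1$ near
$K_i'$ with $\|\eta_i\|\to0$. If $\psi\in C_0^\infty(B_R\setminus S)$, then
$[u_i,(1-\eta_i)\psi]=0$ and $(1-\eta_i)\psi\to\psi$ in $H$. Hence
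$[u,\psi]=0$, and $u$ is an $S$-solution in $B_R$. By step 1,
\[
D(1/R)\leq C_1R^{-1/2},\qquad
|M(1/R)-T(S)M(R)|\leq C_1\big(D(R)+R^{-1/2}\big).
\]
So for large $i$ the function $u_i$ satisfies both estimates with the
constant $2C_1$. This is a contradiction.
\end{proof}

\section{Necessity and sufficiency of the Wiener test}

\subsection{Necessity}

Here we prove Theorem~\ref{necessity}.

\step{1}
We begin with an observation. Suppose that $u=u_f$ satisfies
(\ref{variation}). By Fubini's theorem this implies
\begin{equation}\label{Dint}
\int_0^1D(t)\,\frac{dt}{t}<+\infty,\qquad\mbox{and so}\quad
D(t)\to0\ \mbox{ as }t\to0.
\end{equation}
In polar coordinates (\ref{variation}) reads
\[
\int_{\partial B_1}\int_0^\infty|\nabla u(t\omega)|\,dt\,d\omega<+\infty.
\]
A Sobolev function has a representative which is locally absolutely
continuous on almost every open ray. Hence $u(t\omega)$ has a limit
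$\ell(\omega)$ as $t\to0$, both for almost every $\omega$ and in
$L^1(\partial B_1)$. It follows that the mean value of $|u-\ell(x/|x|)|$
over $B_t$ tends to zero. By (\ref{poincare}) and (\ref{Dint}), so does the
mean value of $|u-M(t)|$. Therefore $\ell(\omega)$ equals a constant $\ell$
almost everywhere, and
\begin{equation}\label{limit}
\ell=\lim_{t\to0}M(t).
\end{equation}

\step{2}
Assume that $K$ is thin at $0$. For $r_j=\theta^jr$ put
\[
\varepsilon(r)=\kappa(3r)+\sum_{j\geq0}\kappa(r_j)
\lesssim\int_0^{6r}\kappa(t)\,\frac{dt}{t}.
\]
Then $\varepsilon(r)\to0$ as $r\to0$. Let $k\in(0,\varepsilon_0)$ be a small
number, and fix $r$ with $\varepsilon(r)<k$. Take $u=u_f$ from
Lemma~\ref{start}. It is a $K$-solution in $B_r$, and Theorem~\ref{sum}
with $J=\infty$ gives
\[
\sum_{j\geq0}D(r_j)+\sup_{j\geq0}|M(r_j)-1|\lesssim k^{1/2}.
\]
Splitting $B_r$ into the layers $r_{j+1}\leq|x|<r_j$ we get
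\[
\int_{B_r}|\nabla u|\,\frac{dx}{|x|^{n-1}}\lesssim\sum_{j\geq0}D(r_j)
<+\infty.
\]
Thus (\ref{variation}) holds. By step 1, $u$ has the limit $\ell$ along
almost every ray, and $|\ell-1|\lesssim k^{1/2}$ by (\ref{limit}). For
small $k$ we conclude that $\ell\neq0$.

\step{3}
We claim that almost every ray has an initial open segment in $\Omega$.
Let $\Xi_j\subset\partial B_1$ be the radial projection of
$K\cap\{r_{j+1}\leq|x|\leq r_j\}$. Let $\eta$ be any test function equal to
$1$ near $K\cap\Bb_{r_j}$. If $\omega\in\Xi_j$, then $\eta(t\omega)=1$ for
some $t\in[r_{j+1},r_j]$, and hence
\[
1\lesssim\frac1{r_j}\int_{r_{j+1}}^{r_j}
\big(\eta^2+r_j^2|\nabla\eta|^2\big)(t\omega)\,dt.
\]
Integrate over $\Xi_j$, apply (\ref{embed}), and take the infimum over
$\eta$. The result is $\mathcal{H}^{n-1}(\Xi_j)\lesssim\kappa(r_j)$. These
numbers are summable, so almost every $\omega$ belongs to only finitely
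many of the sets $\Xi_j$. This proves the claim. In particular $u$ does not
tend to zero within $\Omega$, and the point $0$ is irregular.

\step{4}
For the converse we claim that every $K$-solution in $B_t$ satisfies
\begin{equation}\label{reverse}
M(t)^2\,\kappa(t/4)\lesssim D(t)N(t).
\end{equation}
We may take $t=1$ and drop the argument of $M$, $D$, $N$. Put $z=u-M$. For
$\zeta\in C_0^\infty(B_1)$ we have $[z,\zeta^2u]=[u,\zeta^2u]=0$. Hence, by
(\ref{poincare}),
\[
[z,\zeta^2z]=-M\int z\,L(\zeta^2)\lesssim|M|\,D\,\|\zeta^2\|_{C^{2m}}.
\]
Lemma~\ref{cacc} gives $\|z\|_{W^{m,2}(B_{1/2})}^2\lesssim|M|D+D^2=DN$.
Let $E=K\cap\Bb_{1/4}$, and let $\chi\in C_0^\infty(B_{1/2})$ equal $1$ near
$\Bb_{1/4}$. Since $\chi u\in H(E)$, we have $MU_E=-P_E(\chi z)$. Taking
norms we obtain (\ref{reverse}).

Suppose now that $u_f$ satisfies (\ref{variation}) and that $\ell\neq0$.
By (\ref{Dint}), (\ref{limit}) and (\ref{reverse}),
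$\kappa(t/4)\lesssim D(t)/|\ell|$ for all small $t$. Then (\ref{Dint})
shows that $K$ is thin at $0$. Theorem~\ref{necessity} is proved.

\subsection{Perforated spheres}\label{secsieve}

From now on $L=(-\Delta)^m$, so that $F(x)=c_0|x|^{2m-n}$ with $c_0>0$.
Let $\sigma$ be the normalised surface measure on $\partial B_1$. The number
\[
g(m,n)=\int_{\partial B_1}|x-y|^{2m-n}\,d\sigma(y),\qquad|x|=1,
\]
does not depend on $x$. Let $t$ be the angle between $x$ and $y$, so that
$|x-y|=2\sin(t/2)$. With $\mathrm{B}$ denoting Euler's beta function,
\[
\int_0^\pi\big(2\sin(t/2)\big)^{2m-n}\sin^{n-2}t\,dt
=2^{2m-2}\,\mathrm{B}\Big(m-\frac12,\frac{n-1}2\Big).
\]
Since $g(1,n)=1$, it follows that
\[
g(m,n)=\prod_{j=1}^{m-1}\frac{4(2j-1)}{n+2j-2}.
\]
This expression decreases in $n$. Moreover $g(2,n)=4/n$, $g(3,9)=16/33$, and
\[
\frac{g(m+1,2m+5)}{g(m,2m+3)}
=\frac{4(2m-1)(2m+3)}{(4m+1)(4m+3)}
=\frac{16m^2+16m-12}{16m^2+16m+3}<1.
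\]
Consequently
\begin{equation}\label{threshold}
g(m,n)<\tfrac12\ \mbox{ in case (a) of Theorem~\ref{failure}},
\qquad g(2,8)=\tfrac12.
\end{equation}

A solid obstacle forces both $u$ and its derivatives of order less than $m$
to vanish. We now choose many small obstacles which, in the limit, force
only $u$ to vanish on $\partial B_1$.

\begin{lemma}\label{sieve}
For every $\varepsilon>0$ there is a shell $S$ such that
\[
\Big|T(S)-\Big(1-\frac1{g(m,n)}\Big)\Big|<\varepsilon.
\]
It is a finite union of disjoint closed balls, and some ray from the origin
does not meet it.
\end{lemma}

\begin{proof}
{\bf 1.}
For small $d>0$ let $\{x_i\}$ be a maximal $d$-separated subset of
$\partial B_1$. At most $C(t/d)^{n-1}$ of these points lie in a ball of
radius $t\geq d$. Define $\rho$ and $S$ by
\[
\rho^{\,n-2m+1}=d^{\,n-1},\qquad S=\bigcup_i\Bb(x_i,\rho).
\]
As $m\geq2$, we have $\rho/d\to0$ when $d\to0$. So for small $d$ the balls
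$B(x_i,3\rho)$ are disjoint, $S$ is a shell, and the radial projection of
$S$ does not cover the sphere. We must show that $U_S(0)\to1/g(m,n)$ as
$d\to0$.

For a positive measure $\nu$ write
$I(\nu)=\iint F(x-y)\,d\nu(x)\,d\nu(y)=\|F*\nu\|^2$. Put
\[
I=I(\sigma)=c_0\,g(m,n),\qquad V=I^{-1}F*\sigma.
\]
Then $V=1$ on $\partial B_1$ and $\|V\|^2=1/I$. The derivatives of $F$ of
order at most $2m-2$ are $O(|x|^{2-n})$ near the origin, and so are
uniformly integrable against translates of $\sigma$. Hence
$V\in C^{2m-2}(\Rn)\subset C^m(\Rn)$.

\step{2}
We claim that
\begin{equation}\label{upper}
\limsup_{d\to0}\|U_S\|^2\leq1/I.
\end{equation}
Take $\zeta\in C_0^\infty(B_3)$ equal to $1$ on $B_2$, and put
\[
v=\sum_i\big(V(x)-1\big)\,\zeta\Big(\frac{x-x_i}{\rho}\Big).
\]
On $B(x_i,3\rho)$ we have $|V-1|\lesssim\rho$, and therefore
$|\nabla^mv|\lesssim\rho^{1-m}$. Thus
\[
\|v\|^2\lesssim d^{\,1-n}\rho^{\,n-2m+2}=\rho.
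\]
The function $V-v\in H$ equals $1$ near $S$. So
$\|U_S\|\leq\|V\|+\|v\|$, which proves (\ref{upper}).

\step{3}
Partition $\partial B_1$ into Borel sets $A_i\subset B(x_i,d)$. Let
$\sigma_d$ be the probability measure which spreads the mass $\sigma(A_i)$
uniformly over $B(x_i,\rho)$. Then $\sigma_d\to\sigma$ weakly as $d\to0$.
We claim that
\begin{equation}\label{energy}
\limsup_{d\to0}I(\sigma_d)\leq I.
\end{equation}
Fix $t>0$, and consider the part of $I(\sigma_d)$ where $|x-y|<t$. The pairs
of points lying in the same ball contribute at most
\[
C\sum_i\sigma(A_i)^2\rho^{\,2m-n}\lesssim d^{\,n-1}\rho^{\,2m-n}=\rho.
\]
The pairs lying in different balls contribute at most
\[
C\max_i\sum_{j\colon0<|x_i-x_j|<3t}d^{\,n-1}|x_i-x_j|^{2m-n}
\lesssim t^{2m-1}.
\]
For $|x-y|\geq t$ the kernel coincides with the bounded continuous function
$\min\{F(x-y),c_0t^{2m-n}\}$. By weak convergence, the upper limit in
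(\ref{energy}) is at most $I+Ct^{2m-1}$. Now let $t\to0$.

\step{4}
Since $U_S=1$ almost everywhere on $S$, we have
$[U_S,F*\sigma_d]=\int U_S\,d\sigma_d=1$. By (\ref{upper}) and
(\ref{energy}),
\[
\|U_S-I^{-1}F*\sigma_d\|^2
=\|U_S\|^2-\frac2I+\frac{I(\sigma_d)}{I^2}\to0.
\]
Both functions on the left are polyharmonic in $B_{1/2}$. By (\ref{embed})
and (\ref{interior}), their difference tends to zero at the origin. Finally
$I^{-1}(F*\sigma_d)(0)\to c_0/I=1/g(m,n)$.
\end{proof}

\subsection{Failure of sufficiency}

Here we prove Theorem~\ref{failure}.

\step{1}
We construct $\Omega$. Let $R\geq R_0$ be a large number, to be fixed in
steps 3 and 4. Using Lemma~\ref{sieve} and (\ref{threshold}), choose shells
$S_k$ and numbers $R_k$ for $k\geq1$ as follows. We write $T_k=T(S_k)$ and
$\varepsilon_k=R_k^{-1/2}$.

In case (a) take one shell $S$ with $T=T(S)<-1$, independent of $R$, and put
$S_k=S$, $R_k=R$. In case (b) put $R_k=4^{k-1}R$, and take $S_k$ with
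$|T_k+1|\leq\varepsilon_k^{1/2}$. In both cases, for large $R$,
\begin{equation}\label{params}
T_k\leq-\tfrac12,\qquad
\tfrac12\varepsilon_k\leq\varepsilon_{k+1}\leq\varepsilon_k.
\end{equation}
Given integers $J_k\geq1$, define radii $a_k>s_k>b_k>a_{k+1}$ by
\[
a_1=\tfrac14,\qquad s_k=a_k/R_k,\qquad b_k=s_k/R_k,\qquad
a_{k+1}=\theta^{J_k}b_k.
\]
In case (a) let $\Gamma$ be a closed solid circular cone with vertex $0$
whose axis is a ray missing $S$. In case (b) let $\Gamma=\{0\}$. Put
\[
\Omega=B_1\setminus\Big(\Gamma\cup\bigcup_{k\geq1}s_kS_k\Big),
\qquad K=\Rn\setminus\Omega,\qquad\tau=\capa(\Gamma\cap\Bb_1).
\]

We have $s_k^{-1}K\cap\Bb_{R_k}=S_k\cup K_k'$, where $K_k'$ is a compact
subset of $(\Gamma\cap\Bb_{R_k})\cup\Bb_{2s_{k+1}/s_k}$. By (\ref{union}),
\[
\capa(K_k')\lesssim R_k^{n-2m}\tau+\theta^{J_k(n-2m)}.
\]
We require that for all $k$
\begin{equation}\label{choice}
\capa(K_k')\leq\delta(S_k,R_k),\qquad J_k\tau\leq\varepsilon_k^2,
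\end{equation}
with $\delta$ from Theorem~\ref{thick}. In case (b) we have $\tau=0$, and it
is enough to take each $J_k$ large. In case (a) we first take all $J_k$
equal to one large integer $J$. Then we make the cone so narrow that it
misses $S$ and that (\ref{choice}) holds. This is possible by
(\ref{cylinder}), since $n>2m+1$.

The set $\Omega$ is obtained from the domain $B_1\setminus\Gamma$ by removing
disjoint closed balls which accumulate only at $0$. So it is a bounded
domain, and $0\in\partial\Omega$. By (\ref{params}) and (\ref{Ubound}),
$\capa(S_k)\gtrsim1$. Hence $\kappa(t)\gtrsim1$ for $2s_k\leq t\leq4s_k$,
and (\ref{wiener}) holds.

\step{2}
Let $u$ be a $K$-solution in $B_{a_1}$, and write $M_k$, $D_k$, $N_k$ for
$M(a_k)$, $D(a_k)$, $N(a_k)$. We claim that for large $R$
\begin{equation}\label{period}
D_{k+1}\leq C_*\varepsilon_kN_k,\qquad
|M_{k+1}-T_kM_k|\leq C_*(D_k+\varepsilon_kN_k),
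\end{equation}
where $C_*$ depends only on $m$ and $n$.

First we cross the shell. By (\ref{choice}), Theorem~\ref{thick} applies to
$u(s_k\,\cdot)$. It gives
\[
D(b_k)\lesssim\varepsilon_kN_k,\qquad
|M(b_k)-T_kM_k|\lesssim D_k+\varepsilon_kN_k.
\]
In particular $|M(b_k)|\lesssim N_k$, by (\ref{Ubound}).

Next we cross the gap between the radii $b_k$ and $a_{k+1}$. We have
$K\cap\Bb_{b_k}\subset\Gamma\cup\Bb_{2s_{k+1}}$. So (\ref{union}) and
(\ref{choice}) imply
\[
\sum_{j<J_k}\kappa(\theta^jb_k)
\lesssim J_k\tau+\sum_{j<J_k}\Big(\frac{s_{k+1}}{\theta^jb_k}\Big)^{n-2m}
\lesssim J_k\tau+R_{k+1}^{2m-n}\lesssim\varepsilon_k^2.
\]
For large $R$ this sum is less than $\varepsilon_0$, and Theorem~\ref{sum}
yields
\[
D_{k+1}+|M_{k+1}-M(b_k)|\lesssim D(b_k)+\varepsilon_k^2|M(b_k)|
\lesssim\varepsilon_kN_k.
\]
This proves (\ref{period}).

\step{3}
By (\ref{union}) and (\ref{choice}),
$\kappa(3a_1)\lesssim\tau+R^{2m-n}\lesssim\varepsilon_1^2$. So
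Lemma~\ref{start} provides $f\in C_0^\infty(\Omega)$ such that $u=u_f$ is a
$K$-solution in $B_{a_1}$ and $|M_1-1|+D_1\lesssim\varepsilon_1$. We claim
that, if $R$ is large, then for all $k$
\begin{equation}\label{induction}
M_k\neq0,\qquad D_k\leq\varepsilon_k^{1/2}|M_k|,
\end{equation}
and
\begin{equation}\label{ratio}
\Big|\frac{M_{k+1}}{M_k}-T_k\Big|\leq3C_*\varepsilon_k^{1/2}.
\end{equation}
For $k=1$, (\ref{induction}) follows from the choice of $f$. Suppose that it
holds for some $k$. Then $N_k\leq2|M_k|$, and (\ref{period}) gives
(\ref{ratio}). If $3C_*\varepsilon_1^{1/2}\leq1/4$, then
$|M_{k+1}|\geq|M_k|/4$ by (\ref{params}). If also
$8C_*\varepsilon_1^{1/2}\leq2^{-1/2}$, then
\[
D_{k+1}\leq8C_*\varepsilon_k|M_{k+1}|
\leq(\varepsilon_k/2)^{1/2}|M_{k+1}|
\leq\varepsilon_{k+1}^{1/2}|M_{k+1}|.
\]
Thus (\ref{induction}) holds for $k+1$, and the claim follows. Note that the
numbers $M_k$ alternate in sign.

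\step{4}
In case (a) take $R$ so large that
$\lambda=|T|-3C_*\varepsilon_1^{1/2}>1$. By (\ref{ratio}),
$|M_k|\geq\lambda^{k-1}|M_1|$. The radii $a_k$ form a geometric progression
with ratio $\theta^J/R^2$. Hence $|M_k|\geq c\,a_k^{-\gamma}$ with $c>0$ and
\[
\gamma=\frac{\log\lambda}{\log(R^2/\theta^J)}>0.
\]
Given a small $r$, choose $k$ with $a_k\leq r<a_{k-1}$. The mean values
$M_k$ and $M_{k+1}$ are taken over balls contained in $B_r$, and they have
opposite signs. Since $u=0$ on $K$, this proves part (a).

In case (b), (\ref{ratio}) gives $M_{k+1}/M_k=-1+O(\varepsilon_k^{1/2})$,
and $\sum\varepsilon_k^{1/2}<+\infty$. So $|M_k|$ converges to a positive
number while the signs alternate. This proves part (b).

\medskip
Theorem~\ref{failure} covers every pair $(m,n)$ with $m\geq2$, $n>2m$ which
does not satisfy (\ref{range}). In each case it provides an irregular point
at which (\ref{wiener}) holds. This is the implication
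(i)$\Rightarrow$(ii) of Theorem~\ref{main}. The reverse implication is
contained in \cite{M02}, and so Theorem~\ref{main} is proved.

\end{document}
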